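\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2cm,right=2cm,top=2cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hh}{\mathsf{H}}
\newcommand{\Tr}{\mathsf{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Glo}{\Gamma^{\rm lo}}
\newcommand{\Ghi}{\Gamma^{\rm hi}}

\title[Brownian motion of a kink]{Brownian motion of a kink: convergence to Langevin dynamics\\ and application to domain wall diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

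\begin{document}

\begin{abstract}
We consider a kink of the deterministic wave equation $\partial_t^2\phi-\partial_x^2\phi+U'(\phi)=0$ in thermal equilibrium, and prove that its rescaled velocity converges to an Ornstein-Uhlenbeck process as the temperature tends to zero. The result holds for smooth symmetric double wells which are quadratic near their minima, and requires no spectral assumption. The friction is an explicit integral of the reflection coefficient of the kink. As an application, we show that on longer time scales the position of the kink converges to a Brownian motion whose diffusion constant obeys Einstein's relation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper derives the Langevin equation for a soliton from a translation invariant Hamiltonian field equation. The equation contains neither noise nor damping. Only the initial datum is random, and the soliton is both driven and slowed down by the thermal radiation of its own field.

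The standard model of a domain wall in one space dimension is a \emph{kink} of
\begin{equation}\label{eq:wave}
\partial_t^2\phi-\partial_x^2\phi+U'(\phi)=0,
\end{equation}
that is, a static solution $K$ joining the two minima $\pm1$ of a double well $U$. Following Krumhansl and Schrieffer \cite{KS75}, a typical field at low temperature $\e^2$ is pictured as a dilute gas of kinks surrounded by small oscillations, the \emph{phonons}. Near one kink it has the form
\[
\phi(t,X_t+x)=K(x)+\e u_t(x),\qquad \dot X_t=\e V_t,
\]
with $u$ and $V$ of order one. If $M$ is the mass of the kink and $W=U''(K)-U''(1)$, the balance of momentum formally reads
\begin{equation}\label{eq:introforce}
M\dot V_t\approx\frac{\e}{2}\int W'(x)\,u_t(x)^2\,dx .
\end{equation}
The right-hand side is the radiation pressure. It is a centred quadratic form of a fast field, so it should act as a white noise in the time variable $\tau=\e^2t$. Friction should come from a bias of relative size $\e$ in the same quadratic form. One therefore expects
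\begin{equation}\label{eq:langevin}
dQ=V\,d\tau,\qquad M\,dV=-\gamma V\,d\tau+\sqrt{2\gamma}\,dB,
\end{equation}
where $Q=\e(X-X_0)$ and $B$ is a standard Brownian motion.

Random motion of kinks was seen in molecular dynamics in 1975 \cite{KBKS75}. Wada and Schrieffer \cite{WS78} attributed it to collisions with phonons, and the momentum exchanged in such collisions was studied in \cite{OW85}. Expressions for the friction in terms of scattering data are well known to physicists, see for example \cite{Ar93,CC93}. These derivations are perturbative or kinetic, and they do not control the solution of \eqref{eq:wave} up to the time at which friction acts. As far as we know, \eqref{eq:langevin} has not been proved for any potential $U$.

The closest rigorous results are of four kinds. The Ornstein-Uhlenbeck process has been derived for a heavy body in an ideal or dilute gas \cite{Ho71,DGL81,BGS18}, and for a particle linearly coupled to oscillators \cite{FKM65}. There the Brownian particle is a separate degree of freedom from the outset. Random motion of fronts and solitons has been obtained for equations with external noise \cite{Fu95,BDP95,dBD07}. Gibbs measures are known to concentrate near kinks \cite{OWW14,SSS25}, but these results are static. Finally, the stability theory of kinks \cite{KK11,KMM17,CLY26} treats perturbations of small finite energy, whereas the phonons that matter here occupy a region of length $\e^{-2}$ and have infinite energy.

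We prove \eqref{eq:langevin} in Theorem \ref{thm:main}. In units where $U''(\pm1)=1$, the friction is
\begin{equation}\label{eq:gamma}
\gamma=\frac2\pi\int_0^\infty|R(k)|^2\,\frac{k^3}{(1+k^2)^{3/2}}\,dk,
\end{equation}
where $R(k)$ is the amplitude with which the kink reflects a phonon of wave number $k$. Theorem \ref{thm:diff} shows that, on longer time scales, $X$ is a Brownian motion with diffusion constant $1/\gamma$.

One restriction should be stated at once. We assume that $U$ is exactly quadratic in some neighbourhood of its minima, which may be arbitrarily small but does not depend on $\e$. Thermal phonons then interact only inside the kink. The class contains the smoothed versions of the double-quadratic model \cite{TD79}. It is $C^2$-dense among nondegenerate symmetric double wells with the same behaviour at infinity. A related condition, agreement with a parabola to high order, was used for the asymptotic stability of moving kinks in \cite{KK11}. We do not prove \eqref{eq:langevin} for anharmonic minima. In particular, we do not treat the $\phi^4$ and sine-Gordon kinks, for which $R=0$ and no friction is expected on this time scale. On the other hand, the kink may have any number of internal modes and a threshold resonance.

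The main difficulty is the lack of an evident source of independence. The force \eqref{eq:introforce} contains an interference term between waves arriving from the left and from the right, with phase $e^{2ikX_t}$. Heuristically, this makes the trajectory unstable after a time $\e^{-4/3}$, so an expansion around free motion should not reach the time $\e^{-2}$. Instead, we compare two rates. We show that perturbations of a thermal solution grow at a rate of at most $\e^{0.675}$. A suitable wave packet with wave numbers larger than $\e^{0.335}$, run backwards in time, leaves the kink at a faster rate than this. Adding such a packet to the initial datum therefore has no visible effect on the kink until the packet arrives. This gives a Gaussian integration by parts formula conditionally on the whole past of the kink. The remaining slow phonons contribute only $\e^{1.005}$ to the integral in \eqref{eq:introforce}, which is less than the bias responsible for friction.

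Several tools are borrowed. Gaussian integration by parts as an averaging device goes back to Furutsu and Novikov \cite{No65}, and incoming waves to scattering theory \cite{LP67}. For the martingale approach to motion in a given random force field, see \cite{KP80}. That a centred quadratic form of a fast Gaussian field acts as white noise is shown in \cite{MTV01,AFP21} for externally driven Ornstein-Uhlenbeck fields. As in \cite{AFP21}, we cut time into mesoscopic blocks and split the increments into martingale differences and conditional means.

Section \ref{sec:not} contains the assumptions and the statement of Theorem \ref{thm:main}.

In Section \ref{sec:in} we localize the field near a kink, bound the growth of perturbations, and prove the integration by parts formula.

In Section \ref{sec:weak} we use this formula to compute conditional increments over one block, and deduce Theorem \ref{thm:main}.

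Section \ref{sec:appl} treats the diffusive limit.

\section{Notation and main result}\label{sec:not}

We impose the antiperiodic condition $\phi(t,x+L)=-\phi(t,x)$, which forces a kink to be present and preserves translation invariance. Our assumptions are:
\begin{itemize}
\item[(\textbf{A1})] $U\in C^\infty(\R)$ is even, vanishes at $\pm1$ and is positive elsewhere, $U''$ is bounded, and $\liminf_{y\to\infty}U(y)/y^2>0$;
\item[(\textbf{A2})] $U(y)=\frac12(y-1)^2$ in a neighbourhood of $y=1$;
\item[(\textbf{A3})] $L=L_\e$ is an integer with $\e^{-4}\le L\le\e^{-n_0}$, for some fixed $n_0$.
\end{itemize}
We work on $[0,T]$ with $T=\e^{-3}$. Since $T\ll L$, no signal travels round the ring.

Let $\phi$ be the antiperiodic centred Gaussian field with covariance $\e^2(-\partial_x^2)^{-1}$, and let $\e^{-1}\partial_t\phi$ be an independent antiperiodic white noise. The \emph{Gibbs measure} $\mu_\e$ is obtained by weighting their law with $\exp(-\e^{-2}\int_0^LU(\phi)\,dx)$ and normalizing.

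The kink is the odd solution of $K'=\sqrt{2U(K)}$, and its mass is $M=\int (K')^2=\int_{-1}^1\sqrt{2U}$. The linearized operator on $L^2(\R)$ is
\[
\Hh=-\partial_x^2+1+W,\qquad W=U''(K)-1 .
\]
By (A2), $W$ is even, smooth and compactly supported. Moreover $\Hh K'=0$ and $K'>0$, so $\Hh\ge0$. For $k>0$, let $\psi_k$ be the solution of $\Hh\psi_k=(1+k^2)\psi_k$ such that $\sqrt{2\pi}\,\psi_k$ equals $e^{ikx}+R(k)e^{-ikx}$ to the left of the support of $W$, and $\Tr(k)e^{ikx}$ to the right of it. Put $\psi_{-k}(x)=\psi_k(-x)$ and $\omega=\sqrt{1+k^2}$.

\begin{rmk}\label{rmk:facts}
(i) Since $U'$ is globally Lipschitz, d'Alembert's formula gives a unique global continuous solution of \eqref{eq:wave} for $\mu_\e$-almost every datum. The flow preserves $\mu_\e$, cf.\ \cite{MV94}. Indeed, the Galerkin truncations preserve the truncated measures by Liouville's theorem, and they converge in $L^2\times H^{-1}$ by Gronwall's lemma.

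(ii) We use the following standard facts on compactly supported potentials, see \cite{DT79} and \cite[Chapter 2]{DZ19}. The operator $\Hh$ has finitely many eigenvalues. They are simple, lie in $[0,1)$, and have Schwartz eigenfunctions. If $\Pi_d$ is the projection onto these eigenfunctions and $\Pi_c=1-\Pi_d$, then $m(\sqrt\Hh)\Pi_c$ has kernel
\begin{equation}\label{eq:spectral}
\int_\R m(\omega)\,\psi_k(x)\overline{\psi_k(y)}\,dk .
\end{equation}
For real $k$ we have $|R|^2+|\Tr|^2=1$ and $\operatorname{Re}(R\overline\Tr)=0$. The functions $R,\Tr,\psi_k(x)$ extend analytically from $k>0$ to a strip around the whole real axis. In this strip $R=O((1+|k|)^{-1})$ and $|\partial_x^n\psi_k(x)|\le C_n(1+|k|)^ne^{|x\operatorname{Im}k|}$.

(iii) The constant \eqref{eq:gamma} is finite by (ii), and it is positive. Indeed, if $R$ vanished identically, the solution equal to $e^{ikx}$ on the right would be a multiple of $e^{ikx}$ on the left, for all complex $k\neq0$ by analyticity. For $k=i$ this solution is a multiple of $K'$, which decays on both sides.
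\end{rmk}

Next we define the position of the kink. Let $K_L$ be smooth, odd, antiperiodic and nondecreasing on $[-L/2,L/2]$, obtained from $K$ by cutting off the exponential tails in $L/3\le|x|\le L/3+1$. Fix $b$ so large that $K(b)$ lies in the interior of the interval in (A2), and then fix $\rho>0$ small enough, depending only on $U$. If
\begin{equation}\label{eq:tube}
\|\phi-K_L(\cdot-y)\|_\infty\le\rho\quad\text{for some }y\in\R/2L\Z,
\end{equation}
the implicit function theorem gives a unique $X=y+O(\rho)$ with
\[
\int_{-L/2}^{L/2}\big(\phi(X+x)-K_L(x)\big)K_L'(x)\,dx=0 .
\]
If \eqref{eq:tube} holds for all $t\le T$, we obtain a $C^1$ path $X_t$, which we lift to $\R$. Otherwise we put $X=0$.

\begin{thm}\label{thm:main}
Assume (A1)-(A3), and let $\phi$ solve \eqref{eq:wave} with initial law $\mu_\e$.

(i) For every $n$, the probability that \eqref{eq:tube} fails at some time $t\le T$ is $O(\e^n)$.

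(ii) As $\e\downarrow0$, the process
\[
\Big(\e\,(X_{\tau/\e^2}-X_0),\ \e^{-1}\dot X_{\tau/\e^2}\Big)
\]
converges in law in $C([0,\tau_0],\R^2)$, for every $\tau_0>0$, to the solution $(Q,V)$ of \eqref{eq:langevin} with $Q(0)=0$ and $V(0)\sim N(0,1/M)$ independent of $B$. The friction $\gamma\in(0,\infty)$ is given by \eqref{eq:gamma}.
\end{thm}

We use the following conventions. The symbol $\lesssim$ hides constants independent of $\e$. A quantity is \emph{polynomial} if it is $O(\e^{-C})$ for some $C$, and \emph{negligible} if it is $O(\e^n)$ for all $n$. An event is \emph{overwhelming} if its complement has negligible probability. After Lemma \ref{lem:tube}, quantities defined through $X$ are set to zero outside the event $\Omega_\e$ of that lemma. For deterministic $a$ we write $\xi\prec a$, or $\xi=O_\prec(a)$, if
\[
(\E|\xi|^q)^{1/q}\le C_{q,\eta,n}(\e^{-\eta}a+\e^n)\qquad\text{for all }q,n\ge1,\ \eta>0 .
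\]
Such bounds can be multiplied and integrated. All bounds are uniform in the times and test functions under consideration.

The fields in the frame of the kink will only be paired with functions that are negligible, together with their derivatives, for $|x|\ge L/4$. We cut these functions off, compute as on the line with $K$ in place of $K_L$, and omit the resulting negligible errors. The pairing is denoted by $\la\cdot,\cdot\ra$. Finally, $\delta\in(0,1/200)$ is a small absolute constant, which is fixed in Section \ref{sec:weak}.

\section{Incoming waves}\label{sec:in}

The aim of this section is the integration by parts formula of Proposition \ref{prop:ibp}.

First, we confine the field to a neighbourhood of one kink and bound its fluctuations.

Second, we estimate how fast a perturbation of the solution can grow.

Third, we construct wave packets that leave the kink faster than this when run backwards, and we shift the initial datum along them.

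\subsection{Localization}
The first lemma contains Theorem \ref{thm:main}(i). For related static estimates with Dirichlet conditions, see \cite{OWW14}.

\begin{lem}\label{lem:tube}
There is an overwhelming event $\Omega_\e$ on which \eqref{eq:tube} holds for all $t\le T$, and on which $\phi$ and $\int_0^x\partial_t\phi$ have polynomial $C^{1/3}$ norms on $[0,T]\times[-2L,2L]$.
\end{lem}

\begin{proof}
By Jensen's inequality, the density of $\mu_\e$ with respect to the Gaussian law is at most $\exp(\e^{-C})$. Gaussian tail bounds therefore give the H\"older estimate at time zero, with a larger power of $\e^{-1}$. D'Alembert's formula extends it to $t\le1$, and stationarity to $t\le T$. Using a polynomially fine grid of times, it remains to show that \eqref{eq:tube} is overwhelming at time zero, for every small $\rho$.

Let $E_0<E_1<\dots$ be the eigenvalues of $\mathsf G=-\frac{\e^2}2\partial_y^2+\e^{-2}U(y)$. We have $E_0=O(1)$, and Simon's theorem on symmetric double wells \cite{Si84} states that $\e^2\log(E_1-E_0)\to-\int_{-1}^1\sqrt{2U}=-M$. The eigenfunctions alternate in parity. Hence the Feynman-Kac mass of antiperiodic paths is
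\[
\int e^{-L\mathsf G}(y,-y)\,dy=\sum_n(-1)^ne^{-LE_n}\ge e^{-LE_0}-e^{-LE_1}\ge e^{-LE_0}e^{-(M+o(1))/\e^2}.
\]
Also $e^{-s\mathsf G}(y,y')\lesssim\e^{-1}e^{-sE_0}$ for $s\ge1$. Let $I\subset\R/L\Z$ be a union of at most two intervals of bounded length with integer endpoints. Use the kernel bound outside $I$, and the Schilder-Varadhan upper bound on $I$, where the quadratic growth of $U$ controls the starting points. For every fixed closed set $A\subset C(I)$ this gives
\begin{equation}\label{eq:ldp}
\e^2\log\mu_\e(\phi|_I\in A)\le M-\inf_{A}\int_I\big(\tfrac12(\phi')^2+U(\phi)\big)+o(1).
\end{equation}

The action on an interval is at least the variation of $\int_0^\phi\sqrt{2U}$. Moreover, there is $c_1>0$ such that any function on $\R$ going from $-1$ to $1$ with action at most $M+c_1$ is within $\rho/4$ of a translate of $K$. To see this, note that its action is $M+\frac12\int(\phi'-\sqrt{2U(\phi)})^2$. A minimizing sequence with $\phi(0)=0$ thus converges locally uniformly to $K$, and no action is left for excursions in the tails.

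Put $d=||\phi|-1|$. Take $\rho'$ much smaller than $\rho$ and $c_1$, and then $\ell$ large. A \emph{crossing} is an interval of length at most $2\ell$ at whose endpoints $d\le\rho'$ and $\phi$ has opposite signs. Its action is at least $M-(\rho')^2$. Each of the following configurations has action at least $M+c$, for some $c>0$:
\begin{itemize}
\item[(a)] an interval of length $\ell$ on which $d\ge\rho'$;
\item[(b)] a crossing on which $\phi$ has distance at least $\rho/2$ from all translates of $\pm K$;
\item[(c)] a crossing, together with a non-overlapping interval of length at most $\ell$ on which $d$ passes from $\rho'$ to $\rho/4$.
\end{itemize}
For (b), attach exponential tails at a cost of at most $(\rho')^2$. By \eqref{eq:ldp} and a union bound over $O(L^2)$ sets $I$, it is overwhelming that none of (a)-(c) occurs.

In that case, antiperiodicity and (a) yield a crossing $[x_1,x_2]$ from $-1$ to $1$. By (b), $\phi$ is within $\rho/2$ of some $K(\cdot-y)$ on it. By (a) and (c), $|\phi-1|\le\rho/4$ on $[x_2,x_1+L]$. On the latter interval $|K_L(\cdot-y)-1|\le\rho/2+\rho'$ by monotonicity, and \eqref{eq:tube} follows.
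\end{proof}

On $\Omega_\e$ define $z_t=(u_t,p_t)$, $V_t$ and $Q_t$ by
\[
\phi(t,X_t+\cdot)=K+\e u_t,\qquad\partial_t\phi(t,X_t+\cdot)=\e p_t,\qquad\dot X_t=\e V_t,\qquad Q_t=\e(X_t-X_0).
\]
Then $\la u,K'\ra=0$, and
\begin{equation}\label{eq:motion}
\dot u=p+VK'+\e Vu',\qquad\dot p=-\Hh u-\e N+\e Vp',\qquad V=-\frac{\la p,K'\ra}{M-\e\la u,K''\ra},
\end{equation}
where $N=\e^{-2}\big(U'(K+\e u)-U'(K)-\e U''(K)u\big)$. By (A2), $N$ is supported in $[-b,b]$, and $|N|\lesssim u^2$.

For an antiperiodic pair $h=(h_1,h_2)\in H^1\times L^2$, put
\[
\Lambda_t(h)=\e^{-1}\int_0^L\big(\partial_x\phi\,h_1'+U'(\phi)h_1+\partial_t\phi\,h_2\big)(t,x)\,dx .
\]
By the Cameron-Martin formula and the boundedness of $U''$, the image of $\mu_\e$ under translation by $\e h$ has density
\begin{equation}\label{eq:CM}
\exp\big(\Lambda_0(h)+O(\|h\|_{H^1\times L^2}^2)\big)
\end{equation}
with respect to $\mu_\e$, where the $O$-term is bounded deterministically. In particular $\E e^{\Lambda_t(h)}\le\exp(C\|h\|^2_{H^1\times L^2})$ for all $h$, so $\Lambda_t(h)$ is sub-Gaussian.

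\begin{lem}\label{lem:static}
We have $\sup_{t\le T,\,|x|\le L/4}|u_t(x)|\prec1$. If $f,g$ are supported in $[-L/4,L/4]$, and $f,g'$ are measures of polynomial mass, then
\[
\sup_{t\le T}|\la u_t,f\ra|\prec\|f\|_{H^{-1}},\qquad\sup_{t\le T}|\la p_t,g\ra|\prec\|g\|_{L^2}.
\]
In particular $\sup_{t\le T}|V_t|\prec1$.
\end{lem}

\begin{proof}
Let $f_\perp$ be the component of $f$ orthogonal to $K'$, and let $h_1=\Hh^{-1}f_\perp$. Then $\|h_1\|_{H^1}\lesssim\|f\|_{H^{-1}}$. The function $h_1$ decays exponentially beyond $L/4$, and we cut it off at $L/3$. On $\Omega_\e$, the map $(t,y)\mapsto\Lambda_t(h_1(\cdot-y),0)$ has polynomial H\"older norm. The sub-Gaussian bound on a polynomially fine grid shows that its supremum is $\prec\|f\|_{H^{-1}}$. At $y=X_t$ its value is
\[
\la\Hh u_t+\e N,h_1\ra=\la u_t,f\ra+\e\la N,h_1\ra .
\]
Take $f$ to be the Dirac mass $\delta_x$, and use a grid in $x$ as well. Since $|\e u|\lesssim\rho$, we get $\sup|u|\le O_\prec(1)+C\rho\sup|u|$, which proves the first claim for small $\rho$. The bound for general $f$ now follows from the same identity. For $p$, use the translates of $(0,g)$.
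\end{proof}

\subsection{Growth of perturbations}
Put
\[
\lambda=\e^{0.675},\qquad W_t(x)=\big(U''(\phi(t,x))-1\big)\mathbf 1_{\{|x-X_t|\le b\}}.
\]
What matters below is that the exponent $0.675$ is larger than $2/3$.

\begin{lem}\label{lem:growth}
The following holds on an overwhelming event. If $|q|\le\e^2$ and $w$ solves
\[
\partial_t^2w-\partial_x^2w+(1+W_t+q)w=F
\]
on $[0,t_*]\times\R$, $t_*\le T$, with zero initial data, then
\[
\|(w,\partial_tw)(t)\|_{H^1\times L^2}\le\e^{-1}\int_0^te^{\lambda(t-s)}\|F(s)\|_{L^2}\,ds,\qquad t\le t_* .
\]
\end{lem}

\begin{proof}
In this proof $O(\cdot)$ may hide a factor $\e^{-1/1000}$. By Lemma \ref{lem:static}, all such bounds hold on one overwhelming event, for all times and all $q,w,F$. Write $w,\varpi$ for $w,\partial_tw$ in the frame of the kink. Then
\[
\dot w=\varpi+\e Vw',\qquad\dot\varpi=-\Hh w-\e\big(U'''(K)u+O(\e)\big)w+\e V\varpi'+F .
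\]

We shall use a regularized form of the linearized total momentum. Let $\kappa=\e^{-1/25}$, and let $\chi\in C_c^\infty$ be even and equal to $1$ near $0$. Let $m$ have Fourier transform $\chi(\cdot/\kappa)$, and set
\[
Af=\chi_1\,(m'*f),\qquad\chi_1=\chi(\cdot/\kappa^6).
\]
The functions $(A-\partial_x)K'$ and $(A-\partial_x)^*K'$ are negligible in every Schwartz seminorm. By Lemma \ref{lem:static}, the $H^1$ norms of $Au,Ap$ and the $L^2$ norms of $Au',Ap',AN$ are $O(\kappa^6)$. With $\perp$ denoting components orthogonal to $K'$, define
\[
a_0=\la w,K'\ra,\qquad a_1=\la\varpi,K'\ra+\e\la\varpi,Au\ra-\e\la w,Ap\ra,\qquad a_2^2=\la\Hh w,w\ra+\|\varpi_\perp\|_{L^2}^2 .
\]
Then $a_2$ is equivalent to $\|w_\perp\|_{H^1}+\|\varpi_\perp\|_{L^2}$, and $n=\|w\|_{H^1}+\|\varpi\|_{L^2}$ is equivalent to $|a_0|+|a_1|+a_2$.

Integration by parts shows that $\la\Hh w,w'\ra$ and $\la\varpi_\perp,\varpi'\ra$ are $O(a_2n)$. Hence
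\[
\dot a_0=a_1+O(\e\kappa^6n),\qquad\dot a_2=O(\e n+\|F\|_{L^2}).
\]
From \eqref{eq:motion} and $U'''(K)K'=W'=[\partial_x,\Hh]$ we get
\[
\dot a_1=\e\la w,[A-\partial_x,\Hh]u\ra+\e V\la\varpi,(A-\partial_x)K'\ra+O(\e^2\kappa^6n+\|F\|_{L^2}).
\]
The second term is a negligible multiple of $n$. Since $\Hh K'=0$, the number $\la K',[A-\partial_x,\Hh]u\ra$ is negligible too, so $w$ may be replaced by $w_\perp$ in the first term. Now
\[
[A-\partial_x,\Hh]u=\chi_1''\,(m'*u)+2\chi_1'\,(m''*u)+\big([A,W]u-W'u\big).
\]
The first two summands are $O(\kappa^{-1})$ in $L^2$, because $\|\chi_1'\|_{H^1}\lesssim\kappa^{-3}$. By Taylor's formula, the last one equals $W'(\tilde m*u-u)$ up to $O(\kappa^{-1})$ in $L^2$, where $\tilde m(y)=-ym'(y)$. The kernel $\tilde m$ has integral one and width $\kappa^{-1}$, so this summand is $O(\kappa^{-1})$ in $H^{-1}$. Therefore
\[
\dot a_1=O(\e\kappa^{-1}a_2+\e^2\kappa^6n+\|F\|_{L^2}).
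\]

Let $\lambda_0=(\e^2/\kappa)^{1/3}=\e^{0.68}$, and note that $\e\kappa^6\le\lambda_0$. The quantity $a=|a_0|+\lambda_0^{-1}|a_1|+\lambda_0\e^{-1}a_2$ satisfies $n\lesssim a$ and $\dot a=O(\lambda_0a+\lambda_0^{-1}\|F\|_{L^2})$. Gronwall's lemma completes the proof.
\end{proof}

\subsection{Integration by parts given the past}
Write $z_c=\Pi_cz$ and $z_d=\Pi_dz$. Let $\Phi_s$ be the flow of $\partial_s^2v+\Hh v=0$ on pairs $(v,\partial_sv)$. On $\Pi_c(H^1\times L^2)$ it preserves the scalar product $(h,g)=\la\Hh h_1,g_1\ra+\la h_2,g_2\ra$, whose norm we denote by $\|h\|$. For $h$ in this space, set
\[
z(h)=\la u,\Hh h_1\ra+\la p,h_2\ra,\qquad\text{so that}\qquad(\Phi_sz)(h)=z(\Phi_{-s}h).
\]
By Lemma \ref{lem:static}, $z_t(h)\prec\|h\|$ whenever $\Hh h_1$ and $h_2'$ are measures of polynomial mass with negligible tails.

We call $h$ \emph{admissible} if, for $|s|\le T$, the pair $\Phi_sh$ is polynomial in every Sobolev norm and negligible in every Schwartz seminorm on $|x|\ge L/8$. We call it \emph{incoming} if in addition
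\begin{equation}\label{eq:incoming}
|(\Phi_{-s}h)(x)|\le\exp\big(|x|-\e^{-\delta/2}-3\lambda s\big),\qquad0\le s\le T,\ x\in\R .
\end{equation}

To construct such vectors, let $\alpha=0.999$. Fix a Gevrey function $0\le\theta\le1$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\theta^{(n)}|\le C^{n+1}(n!)^{1/\alpha}$. Put
\[
\Theta_\nu=\theta\big((\sqrt\Hh-1)/\nu\big)\Pi_c .
\]
For a pair of distributions $f=(f_1,f_2)$ let $\hat f=(\Hh^{-1}\Pi_cf_1,\Pi_cf_2)$, so that $z(\hat f)=\la u_c,f_1\ra+\la p_c,f_2\ra$. A single distribution $f$ is identified with $(f,0)$.

\begin{lem}\label{lem:packets}
Let $f_1,f_2$ be supported in $[-D,D]$, $D\le\e^{-1}$, and bounded in the dual of $C^2$. Let $\e^{0.67}\le\nu\le\nu'\le\e^{-4}$ and $0\le s\le\e^{-1}$.

(i) The vector $\Phi_{-s}\Theta_\nu\hat f$ is admissible.

(ii) If $\nu\le1$ and $\nu s\ge\max(\e^{-\delta},D^2)$, then $\Phi_{-s}(\Theta_{\nu'}-\Theta_\nu)\hat f$ is incoming.

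(iii) If $h$ is admissible with spectral support in $\{\sqrt\Hh\le1+2\nu\}$, and $s\le t\le T$, then
\[
z_t(h)-z_{t-s}(\Phi_{-s}h)\prec\e s(1+\nu)\|h\| .
\]
\end{lem}

\begin{proof}
(i) For $|s'|\le2T$, the components of $\Phi_{s'}\Theta_\nu\hat f$ are sums of terms $m(\sqrt\Hh)f_i$. Here $m$ is smooth and even, has support of polynomial length, and satisfies $|m^{(n)}|\le C_n\e^{-C}T^n$. This gives the Sobolev bounds. The tail bounds follow by writing $m(\sqrt\Hh)$ as a Fourier superposition of the operators $\cos(\sigma\sqrt\Hh)$, which propagate with speed one, and using $L\ge T/\e$.

(ii) By \eqref{eq:spectral}, the components of $\Phi_{-s-s'}(\Theta_{\nu'}-\Theta_\nu)\hat f$ at $x$ are sums of integrals $\int e^{\pm i(s+s')\omega}a(\omega)\,d\omega$ over $1+\nu\le\omega\le1+2\nu'$. The amplitude $a$ is the cutoff times a function which is analytic in discs of radius $c\nu$ around these points. By Remark \ref{rmk:facts}(ii), that function is bounded there by $\e^{-C}e^{|x|+D}$. Cauchy's estimates give
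\[
|a^{(n)}|\le\e^{-C}e^{|x|+D}(C/\nu)^n(n!)^{1/\alpha}.
\]
Integrating by parts $n$ times and optimizing in $n$, we bound the integrals by $\e^{-C}\exp(|x|+D-c(\nu s)^\alpha-c(\nu s')^\alpha)$. For $0\le s'\le T$ we have $(\nu s')^\alpha\ge\e^{0.673}s'$. Since $\lambda=\e^{0.675}$, this implies \eqref{eq:incoming} for small $\e$.

(iii) Let $g=\Phi_{\sigma-t}h$. By \eqref{eq:motion},
\[
\frac{d}{d\sigma}z_\sigma(g)=-\e V\big(\la u,(\Hh g_1)'\ra+\la p,g_2'\ra\big)-\e\la N,g_2\ra,
\]
and this is $\prec\e(1+\nu)\|h\|$ by Lemma \ref{lem:static}.
\end{proof}

The momentum of the kink will be measured by
\begin{equation}\label{eq:P}
P=-\la p,K'\ra-\e\la p,u_d'\ra+\e\la p_d',u_c\ra .
\end{equation}
Note that $\sup_{t\le T}|P_t-MV_t|\prec\e$. A \emph{past observable at time $t$} is a function of the path $(Q_s,P_s,z_{d,s})_{s\le t}$ which, on $\Omega_\e$, has polynomial size and a polynomial Lipschitz constant for the supremum norm.

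\begin{prop}\label{prop:ibp}
Let $F$ be a past observable at time $t\le T$, let $h$ be incoming, and let $g^1,\dots,g^m$ be admissible, with $m\ge0$ fixed. Then, up to a negligible error,
\[
\E\Big[F\,z_t(h)\prod_iz_t(g^i)\Big]=\sum_i(h,g^i)\,\E\Big[F\prod_{j\neq i}z_t(g^j)\Big].
\]
\end{prop}

\begin{proof}
Let $r=\e^n$ with $n$ large. The exponents $C$ below do not depend on $n$. For $y\in\R/2L\Z$, cut $\Phi_{-t}h$ off smoothly in $L/7\le|x|\le L/6$, translate it by $y$, and call the result $h^y$. Let $\bar g$ solve $\partial_s^2\bar g+\Hh_y\bar g=0$ on the line with data $h^y$, where $\Hh_y=-\partial_x^2+1+W(\cdot-y)$. For $s\le t$, the pair $(\bar g,\partial_s\bar g)(s)$ is supported in $|x-y|\le L/4$. It equals $(\Phi_{s-t}h)(\cdot-y)$ exactly on $|x-y|\le L/8$, and up to a negligible error elsewhere.

Extend $h^y$ antiperiodically, and let $\tilde\phi$ be the solution whose datum is that of $\phi$ plus $\e rh^y$. By \eqref{eq:CM} and the Cauchy-Schwarz inequality, it is overwhelming that both $\phi$ and $\tilde\phi$ satisfy Lemmas \ref{lem:tube} and \ref{lem:growth} and have $|\dot X|\le\lambda$. We work on this event.

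\emph{First, the shift does not change the past.} Suppose that $|X_t-y|\le1$, so that $|X_s-y|\le1+\lambda(t-s)$ for $s\le t$. By \eqref{eq:incoming},
\begin{equation}\label{eq:small}
|\bar g(s,x)|+|\partial_s\bar g(s,x)|\lesssim\exp\big(-\tfrac12\e^{-\delta/2}-2\lambda(t-s)\big)\quad\text{if }|x-y|\le\tfrac12\e^{-\delta/2}+1+\lambda(t-s).
\end{equation}
Write $\tilde\phi-\phi=\e r(\bar g+w)$ on the period centred at $y$. By finite speed of propagation, $w$ is supported in $|x-y|\le L/4$. As long as $\|\tilde\phi-\phi\|_\infty\le\e^3$, it solves on the line, with zero data,
\[
\partial_s^2w-\partial_x^2w+(1+W_s+q)w=\big(W(\cdot-y)-W_s-q\big)\bar g .
\]
Here $q=\int_0^1\big(U''(\phi+\sigma(\tilde\phi-\phi))-U''(\phi)\big)d\sigma$ is $O(\e^3)$. By (A2), it vanishes for $|x-X_s|>b$. Thus the right-hand side is supported where \eqref{eq:small} holds. Lemma \ref{lem:growth} shows that $(w,\partial_sw)$ is negligible in $H^1\times L^2$. Since $\bar g$ is polynomial and $n$ is large, a continuity argument extends this to all $s\le t$.

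Hence $\tilde\phi-\phi$ and its time derivative are negligible within distance $\frac12\e^{-\delta/2}$ of $X_s$. The variables $X_s,P_s,z_{d,s}$ are defined through pairings with fixed Schwartz functions centred at $X_s$. They therefore change negligibly, uniformly in $s\le t$, and so does $F$. The same holds if $|\tilde X_t-y|\le1$, by exchanging the two solutions. If $|X_t-y|\le2r$, we also obtain
\begin{equation}\label{eq:shiftz}
\tilde z_t(g^i)=z_t(g^i)+r(h,g^i)+O(r^2\e^{-C}).
\end{equation}

\emph{Second, we identify the logarithmic derivative.} Let $|X_t-y|\le2r$ and $v=\e^{-1}(\phi-K(\cdot-y))$. On $|x-y|\le L/4$, the function $\partial_s^2v+\Hh_yv$ is $O(\e^{-1})$. By (A2), it vanishes unless $|x-y|\le b+|X_s-y|$. By \eqref{eq:small}, the quantity $\la v,\Hh_y\bar g\ra+\la\partial_sv,\partial_s\bar g\ra$ thus has negligible derivative on $[0,t]$. For the same reason, its value at $s=0$ differs negligibly from $\Lambda_0(h^y)$. Evaluating it at $s=t$ gives
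\begin{equation}\label{eq:logder}
\Lambda_0(h^y)=z_t(h)+O(r\e^{-C}).
\end{equation}

\emph{Third, we average over $y$.} Let $\varrho$ be a fixed smooth probability density rescaled to have support in $[-r,r]$, and put $\Psi_y=\varrho(X_t-y)F\prod_iz_t(g^i)$. The vector $h^y$ is deterministic, so \eqref{eq:CM} gives
\[
\E[\tilde\Psi_y-\Psi_y]=\E\big[\Psi_y\big(e^{r\Lambda_0(h^y)+O(r^2\e^{-C})}-1\big)\big].
\]
Divide by $r$ and integrate over $y$. Since $\int\varrho=1$, the first step together with \eqref{eq:shiftz} and \eqref{eq:logder} yields the claimed identity with error $O(r\e^{-C})$. As $n$ is arbitrary, the error is negligible.
\end{proof}

\section{Weak convergence}\label{sec:weak}

We now prove Theorem \ref{thm:main}(ii).

First, we write the force as a quadratic form plus a cubic correction.

Second, we compute conditional increments over a mesoscopic block of time, treating low and high frequencies separately.

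Third, we sum over blocks and pass to the limit in a martingale problem.

Throughout, $\E_0$ denotes expectation with $z_d$ held fixed and $z_c$ a centred Gaussian field with $\E_0[z(h)z(g)]=(h,g)$. The law of $z_c$ is invariant under $x\mapsto-x$. We use the scales
\[
\nu_1=\e^{4\delta},\qquad S=\e^{-5\delta},\qquad\Delta=\e^{-0.7}.
\]
In expressions $S^C$, the exponent $C$ is an absolute constant, independent of $\delta$.

\subsection{The force on the kink}
Let $u^s$ be the first component of $\Phi_sz$. The \emph{elementary functionals} are $u^s(x)$, with $0\le s\le S$ and $|x|\le S$, and $\la p,f\ra$, with $f$ from a fixed finite set of Schwartz functions, cut off smoothly to $[-S,S]$. A polynomial in $z$ is \emph{tame} if, up to negligible tails, it is an integral of products of at most four elementary functionals against a measure of mass $O(S^C)$.

The kernel of $\Sigma_s=\sin(s\sqrt\Hh)/\sqrt\Hh$ is supported in $|x-y|\le s$, and has norm $O(1+s)$ in $L^2(dy)$. By d'Alembert's formula, its first derivatives are measures of mass $O((1+s)^C)$. Thus Lemma \ref{lem:static} applies to elementary functionals, and tame polynomials of $z_t$ are $\prec S^C$.

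Put $V^0=-\la p,K'\ra/M$ and $N^0=\frac12U'''(K)u^2$. These approximate $V$ and $N$ up to $O_\prec(\e)$.

\begin{lem}\label{lem:force}
We have
\[
\dot P=\e\,\Gamma(u)+\e^2\,\Gamma_3(z)+O_\prec(\e^3),\qquad\Gamma(u)=\frac12\int W'u_c^2,
\]
where $\Gamma_3$ is a tame cubic form which vanishes when $z_c=0$.
\end{lem}

\begin{proof}
By \eqref{eq:motion} and \eqref{eq:P}, $\dot P$ is an explicit function of $z$, and by density it suffices to compute it for Schwartz $z$. For such $z$,
\[
P=-\la p,K'+\e u'\ra+\e\la p_c,u_c'\ra .
\]
The first term is the total momentum divided by $\e$, so its derivative along \eqref{eq:motion} vanishes. Since $-\la\Hh u_c,u_c'\ra=\Gamma(u)$, the second term gives
\[
\dot P=\e\Gamma(u)+\e^2\Big(V\la\Pi_cp_d',u_c'\ra-V\la p_c',\Pi_cu_d'\ra-\la\Pi_cN,u_c'\ra\Big).
\]
Here $\la\Pi_cN,u_c'\ra=\la N,u'\ra-\la N,u_d'\ra-\la\Pi_dN,u_c'\ra$. Regarding $N$ as a function $N(x,u)$, we have
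\[
\la N,u'\ra=-\int\!\!\int_0^{u(x)}\partial_xN(x,v)\,dv\,dx=-\frac16\int(U'''(K))'u^3+O\Big(\e\sup_{[-b,b]}u^4\Big).
\]
In all other terms the derivatives can be moved onto fixed Schwartz functions. We obtain $\Gamma_3$ by replacing $V,N$ with $V^0,N^0$.
\end{proof}

The next lemma shows that slow phonons exert little pressure, whether or not there is a threshold resonance.

\begin{lem}\label{lem:threshold}
There is a finite signed measure $\varsigma$ on pairs $(f,g)$ of distributions, supported in $[-b,b]$ and bounded in the dual of $C^2$, such that
\[
\int W'v_1v_2\,dx=\int\la v_1,f\ra\la v_2,g\ra\,d\varsigma\qquad\text{for all smooth }v_1,v_2 .
\]
For each pair there is $i\in\{0,1,2\}$ with $|\la\psi_k,f\ra|\lesssim|k|^i$ and $|\la\psi_k,g\ra|\lesssim|k|^{2-i}$ for $|k|\le1$. Consequently, for small $\nu$,
\begin{equation}\label{eq:threshold}
\|\Theta_\nu\hat f\|\,\|\Theta_\nu\hat g\|\lesssim\nu^{3/2},\qquad J(k,k'):=\int W'\,\overline{\psi_k}\,\psi_{k'}\,dx=O\big(\min(1,k^2+k'^2)\big).
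\end{equation}
\end{lem}

\begin{proof}
Let $y_e,y_o$ be the even and odd solutions of $y''=Wy$ with $y_e(0)=y_o'(0)=1$. By variation of constants,
\[
v(x)=v(0)y_e(x)+v'(0)y_o(x)+\int_0^x\mathcal G(x,x')\,((\Hh-1)v)(x')\,dx',
\]
with $\mathcal G$ bounded on $[-b,b]^2$. Insert this for $v_1$ and $v_2$. Terms containing $(\Hh-1)v_j$ are of the required type, since $(\Hh-1)\psi_k=k^2\psi_k$. The terms with $y_e^2$ and $y_o^2$ vanish because $W'$ is odd.

The mixed terms have coefficient $\int W'y_ey_o=-[y_e'y_o']_{-\infty}^\infty$. If this is not zero, then neither $y_e$ nor $y_o$ is bounded. By parity, $y''=Wy$ then has no nonzero bounded solution. Hence $\lim_{k\to0}\psi_k=0$, so that $|\psi_k(0)|+|\psi_k'(0)|\lesssim|k|$ and we can take $i=1$. Finally, \eqref{eq:threshold} follows from \eqref{eq:spectral}.
\end{proof}

We split the quadratic force as
\[
\Gamma=\Glo+\Ghi,\qquad\Glo(u)=\frac12\int W'(\Theta_{\nu_1}u)^2,
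\]
and define the approximate friction by a Green-Kubo integral,
\[
\gamma_\e=\int_0^S\E_0\big[\Gamma(u)\,\Ghi(u^s)\big]\,ds .
\]

\begin{lem}\label{lem:gamma}
$\gamma_\e\to\gamma$ as $\e\downarrow0$.
\end{lem}

\begin{proof}
By parity, $\Gamma$ and $\Glo$ are centred under $\E_0$. Wick's formula and \eqref{eq:spectral} give
\[
\E_0[\Gamma(u)\Gamma(u^s)]=\frac12\iint|J(k,k')|^2\,\frac{\cos\omega s\,\cos\omega's}{\omega^2\omega'^2}\,dk\,dk' .
\]
For $\Glo(u^s)$ the integrand acquires a cutoff to $k^2,k'^2\lesssim\nu_1$. By \eqref{eq:threshold}, its contribution to $\gamma_\e$ is $O(S\nu_1^3)=o(1)$.

Integration in $s$ produces the kernels $\frac{\sin S(\omega\pm\omega')}{2(\omega\pm\omega')}$. For fixed $k\ne0$, the integral in $k'$ converges by Dirichlet's theorem and the Riemann-Lebesgue lemma. Without the factor $\omega^{-2}$, it is bounded uniformly in $k$ and $S$. For $|k|\ge1$ this follows from the boundedness of $J$ and $\partial_{k'}J$. For $|k|\le1$ and $|k'|\notin[|k|/2,2|k|]$, the ratio $|J|^2/|\omega-\omega'|$ is bounded by \eqref{eq:threshold}. In the remaining range, the amplitude $|J|^2/(\omega'|k'|)$ in the variable $\omega'$ has bounded supremum and variation. Dominated convergence therefore gives
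\[
\lim_{\e\downarrow0}\gamma_\e=\frac\pi4\int_0^\infty\sum_{\pm,\pm}|J(\pm k,\pm k)|^2\,\frac{dk}{k\,\omega^3}.
\]
For $\psi=a_+\psi_k+a_-\psi_{-k}$ we have $W'|\psi|^2=-\big(|\psi'|^2+(k^2-W)|\psi|^2\big)'$. The asymptotics of $\psi$ then yield
\[
\int W'|\psi|^2=\frac{2k^2}\pi\Big(|R|^2\big(|a_+|^2-|a_-|^2\big)+2\operatorname{Re}\big(R\overline\Tr\,a_+\overline{a_-}\big)\Big).
\]
Thus the sum over signs equals $8\pi^{-2}k^4(|R|^4+|R\Tr|^2)=8\pi^{-2}k^4|R|^2$, which gives \eqref{eq:gamma}.
\end{proof}

\subsection{Discretization}
A \emph{test function} is a function $\varphi(Q,P)$ whose derivatives of orders $0$ to $3$ are $O(1+P^2)$, uniformly in $\e$. We write $\varphi_t=\varphi(Q_t,P_t)$, and $\varphi',\varphi''$ for derivatives in $P$. Let
\[
\mathcal A_\e\varphi=\frac PM\,\partial_Q\varphi+\gamma_\e\Big(\varphi''-\frac PM\,\varphi'\Big).
\]
The discretized version of Theorem \ref{thm:main}(ii) is the following.

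\begin{prop}\label{prop:block}
Suppose $\delta$ is small enough. Let $G$ be a past observable at time $t_0\le T-2\Delta$ with $|G|\le1$, and let $\varphi$ be a test function. Then
\[
\Big|\E\,G\Big(\varphi_{t_0+2\Delta}-\varphi_{t_0+\Delta}-\e^2\int_{t_0+\Delta}^{t_0+2\Delta}(\mathcal A_\e\varphi)_t\,dt\Big)\Big|\lesssim\e^{2+\delta/2}\Delta .
\]
\end{prop}

In the next three lemmas $G$ and $\varphi$ are as in the proposition, and $t_0+\Delta/2\le t\le T$. We shall use that, during a time $s$, the first two derivatives of $\varphi$ change by $O_\prec(\e s)$ along the path. Moreover, if $\Hh e_j=\omega_j^2e_j$ with $\omega_j>0$, then \eqref{eq:motion} gives
\begin{equation}\label{eq:discrete}
\frac d{dt}\la u,e_j\ra=\la p,e_j\ra+O_\prec(\e),\quad\frac d{dt}\la p,e_j\ra=-\omega_j^2\la u,e_j\ra+O_\prec(\e),\quad\frac d{dt}\la p,K'\ra=O_\prec(\e).
\end{equation}
Since $\la u,K'\ra=0$, the vectors $z_{d,t}$ and $z_{d,t-s}$ are thus related by a bounded linear group, up to $O_\prec(\e s)$.

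\begin{lem}\label{lem:local}
If $\mathcal T$ is tame and $\psi\in\{\varphi',\varphi''\}$, then
\[
\E[G\,\psi_t\,\mathcal T(z_t)]=\E[G\,\psi_t\,(\E_0\mathcal T)(z_{d,t})]+O(\e^{1/21}S^C).
\]
\end{lem}

\begin{proof}
It suffices to treat a product of elementary functionals. Each is a linear form in $z_d$ with coefficients $O(S)$, plus $z(h)$. Here $h=\Phi_{-s}\hat f$, where $0\le s\le S$ and $f$ is supported in $[-S,S]$. By \eqref{eq:spectral} and the boundedness of $\psi_k$,
\begin{equation}\label{eq:tails}
\|h\|\lesssim1,\qquad\|\Theta_\nu h\|\lesssim\nu^{1/4},\qquad\|h-\Theta_{\nu'}h\|\lesssim(\nu')^{-1/2}\qquad(\nu\le1\le\nu').
\end{equation}
Take $\nu=\e^{1/5}$ and $\nu'=\e^{-1/10}$, and replace each $h$ by $(\Theta_{\nu'}-\Theta_\nu)h$. This costs $O_\prec(\e^{1/20}S^C)$ on both sides.

Next express all factors at time $t'=t-\e^{-1/2}$. By Lemma \ref{lem:packets}(iii) and \eqref{eq:discrete}, this costs $O_\prec(\e^{2/5}S^C)$. By Lemma \ref{lem:packets}(ii), all vectors are now incoming, and the other factors form a past observable at time $t'$. Repeated use of Proposition \ref{prop:ibp} gives Wick's formula, with covariances unchanged by $\Phi$. Finally, return $\psi$ and $z_d$ to time $t$.
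\end{proof}

This precision suffices for terms of order $\e^2$ in $\dot P$. For $\Gamma$ we need an error $o(\e)$.

\begin{lem}\label{lem:low}
$\big|\E[G\,\varphi'_t\,\Glo(u_t)]\big|\lesssim\e^{1+\delta/2}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:threshold}, $\Glo=\frac12\int B_{\nu_1}\,d\varsigma$, where $B_\nu=z(\Theta_\nu\hat f)\,z(\Theta_\nu\hat g)$. Since $\E_0\Glo=0$, it is enough to estimate $\E[G\varphi_t'(B_{\nu_1}(z_t)-\E_0B_{\nu_1})]$. Halve $\nu_1$ repeatedly until it reaches $\nu_0\in[\e^{0.67},2\e^{0.67})$. By \eqref{eq:threshold}, both $B_{\nu_0}(z_t)$ and $\E_0B_{\nu_0}$ are $\prec\nu_0^{3/2}\lesssim\e^{1.005}$.

The other terms in the telescoping sum are
\[
B_{2\nu}-B_\nu=z\big((\Theta_{2\nu}-\Theta_\nu)\hat f\big)\,z(\Theta_{2\nu}\hat g)+z(\Theta_\nu\hat f)\,z\big((\Theta_{2\nu}-\Theta_\nu)\hat g\big).
\]
Express these products and $\varphi'_t$ at time $t-s$, where $s=\e^{-\delta}/\nu\le\Delta/2$. By Lemma \ref{lem:packets}(iii) and \eqref{eq:threshold}, the error is $\prec\e s\nu^{3/2}=\e^{1-\delta}\nu^{1/2}$. In each product one vector is now incoming and the other is admissible. By Proposition \ref{prop:ibp}, the product can be replaced by its $\E_0$-mean. The errors sum to $O_\prec(\e^{1-\delta}\nu_1^{1/2})=O_\prec(\e^{1+\delta})$.
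\end{proof}

\begin{lem}\label{lem:high}
There is a linear form $\mathfrak l_\e$ with coefficients $O(S^C)$, independent of $G,\varphi,t$, such that
\[
\E[G\,\varphi_t'\,\Ghi(u_t)]=\e\,\E\big[G\big(\gamma_\e\varphi''_t+\varphi'_t\,\mathfrak l_\e(z_{d,t})\big)\big]+O(\e^{1+1/21}S^C).
\]
\end{lem}

\begin{proof}
We also write $\Ghi$ for the associated symmetric bilinear form. It has the form
\[
\Ghi(v_1,v_2)=\frac12\int W'v_1v_2+\iint\mathcal K(x,y)v_1(x)v_2(y)\,dx\,dy .
\]
Here $\mathcal K$ is a Schwartz function, and $\mathcal K$ and its gradient are bounded. As in Lemma \ref{lem:packets}(i), they are negligible outside $[-S,S]^2$, because $\nu_1S=\e^{-\delta}$. In particular, after an integration by parts, $\Ghi(v,v')$ involves no derivative of $v$.

Differentiating the linear equation in $x$ shows that the first component of $\Phi_sz'$ is
\[
\partial_xu^s+\int_0^s\Sigma_{s-\sigma}(W'u^\sigma)\,d\sigma .
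\]
Define
\[
\mathcal C_s(z)=2\,\Ghi\Big(u^s,\ V^0\partial_xu^s+V^0\int_0^s\Sigma_{s-\sigma}(W'u^\sigma)\,d\sigma-\Sigma_sN^0\Big).
\]
This is a tame cubic form. It vanishes when $z_c=0$, since $\Ghi$ depends only on continuous components. For the same reason, the term $VK'$ in \eqref{eq:motion} does not affect $\Ghi$. Differentiating $\varphi'_{t-s}\Ghi(u^s_{t-s})$ in $s$, and using \eqref{eq:motion} and Lemma \ref{lem:force}, we obtain
\begin{equation}\label{eq:duhamel}
\varphi_t'\,\Ghi(u_t)=\varphi'_{t-S}\,\Ghi(u^S_{t-S})+\e\int_0^S\Big(\varphi''\,\Gamma(u)\Ghi(u^s)+\varphi'\,\mathcal C_s(z)\Big)_{t-s}ds+O_\prec(\e^2S^C).
\end{equation}
The exact identity behind \eqref{eq:duhamel} contains no derivative of $u$ or $p$. It therefore passes from smooth solutions to ours by approximation of the initial datum.

Consider the first term on the right, and recall that
\[
\Ghi(v)=\frac12\int W'\,\big((\Pi_c-\Theta_{\nu_1})v\big)\big((\Pi_c+\Theta_{\nu_1})v\big).
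\]
By \eqref{eq:tails}, we may replace $\Pi_c$ by $\Theta_{\e^{-4}}$ at a cost $O_\prec(\e^2)$. For $v=u^S_{t-S}$, the first factor at $x$ is then $z_{t-S}(h)$ with $h=\Phi_{-S}(\Theta_{\e^{-4}}-\Theta_{\nu_1})\hat\delta_x$. This vector is incoming by Lemma \ref{lem:packets}(ii). By Proposition \ref{prop:ibp}, the product can be replaced by its $\E_0$-mean. The mean is even in $x$, so its integral against $W'$ vanishes.

Apply Lemma \ref{lem:local} to the integral in \eqref{eq:duhamel}. Every monomial of $\mathcal C_s$ contains a factor $z_c$, and odd Gaussian moments vanish. Hence $\E_0\mathcal C_s$ is linear in $z_d$. It remains to move $\varphi',\varphi''$ and $z_d$ from time $t-s$ to time $t$, using \eqref{eq:discrete}.
\end{proof}

\subsection{Proof of the discretized version}
By Lemma \ref{lem:force},
\[
\frac{d}{dt}\varphi_t=\e\,\varphi'\,\Gamma(u)+\e^2\Big(\frac PM\,\partial_Q\varphi+\varphi'\,\Gamma_3(z)\Big)+O_\prec(\e^3).
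\]
Apply Lemmas \ref{lem:low} and \ref{lem:high} to $\Gamma$. Apply Lemma \ref{lem:local} to $\Gamma_3$, whose $\E_0$-mean is again linear in $z_d$. Fix $\delta$ so small that $\e^{1/21}S^C\le\e^\delta$ for the exponents $C$ which occur. Then
\[
\E\Big[G\,\frac d{dt}\varphi_t\Big]=\e^2\,\E\Big[G\Big(\frac PM\,\partial_Q\varphi+\gamma_\e\varphi''+\varphi'\,\tilde{\mathfrak l}_\e(z_d)\Big)_t\Big]+O(\e^{2+\delta/2}),
\]
where $\tilde{\mathfrak l}_\e$ is a linear form with coefficients $O(S^C)$, independent of $G,\varphi,t$.

Integrate over $[t_0+\Delta,t_0+2\Delta]$. By \eqref{eq:discrete}, each coordinate of an internal mode is, up to $O_\prec(\e)$, the time derivative of a quantity $\prec1$. An integration by parts in time bounds its integral against $\varphi'$ by $O_\prec(1+\e\Delta)$. Even after multiplication by $S^C$, this is smaller than $\e^\delta\Delta$. The remaining coordinate of $z_d$ is $\la p,K'\ra=-P+O_\prec(\e)$. Thus Proposition \ref{prop:block} holds with the drift $-\gamma_\e P/M$ replaced by $c_\e P$, for some number $c_\e$ independent of $G,\varphi,t_0$.

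Stationarity determines $c_\e$. Take $G=1$ and $\varphi=P^2$. The expected increment of $\varphi$ is negligible. Moreover $\E P_t^2=M+O(\e^{1/2})$, because at a fixed time $\e^{-1}\partial_t\phi$ is a white noise independent of $\phi$. It follows that $c_\e=-\gamma_\e/M+O(\e^{\delta/2})$, which proves Proposition \ref{prop:block}. \qed

\subsection{Weak convergence of the velocity}
Proposition \ref{prop:block} requires $G$ to be Lipschitz. To obtain conditional expectations, we blur the observations slightly, leaving the dynamics unchanged. Let $\zeta_j$ be independent standard Gaussian vectors in $\R^2$, independent of $\phi$, and put
\[
\xi_j=(Q_{j\Delta},P_{j\Delta})+\e^{10}\zeta_j,\qquad\mathcal F_j=\sigma(\xi_0,\dots,\xi_j).
\]

\begin{cor}\label{cor:mart}
For every test function $\varphi$ there is an $(\mathcal F_n)$-martingale $\mathcal M_n$, with $\mathcal M_0=0$, such that for $1\le\tau\le\e^{-1/2}$,
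\[
\E\max_{n\e^2\Delta\le\tau}\Big|\varphi(\xi_n)-\varphi(\xi_0)-\e^2\Delta\sum_{j<n}\mathcal A_\e\varphi(\xi_j)-\mathcal M_n\Big|\lesssim\e^{\delta/2}\tau .
\]
\end{cor}

\begin{proof}
Let $D_j=\varphi(\xi_{j+1})-\varphi(\xi_j)-\e^2\Delta\,\mathcal A_\e\varphi(\xi_j)$. On each block $(Q,P)$ varies by $O_\prec(\e\Delta)=O_\prec(\e^{0.3})$, so $D_j\prec\e^{0.3}$. Put $D_j^0=\E[D_j|\mathcal F_j]$ and $D_j^1=\E[D_j|\mathcal F_{j-1}]$.

The sign of $D_j^1$, averaged over the variables $\zeta_i$, is a past observable at time $(j-1)\Delta$. Indeed, it is a Gaussian convolution of a bounded function, with Lipschitz constant $O(\sqrt j\,\e^{-10})$. Hence Proposition \ref{prop:block} gives $\E|D_j^1|\lesssim\e^{2+\delta/2}\Delta$ for $j\ge1$. Take
\[
\mathcal M_n=\sum_{j=0}^{n-1}(D_j-D_j^0)+\sum_{j=1}^n(D_j^0-D_j^1).
\]
The expression to be estimated equals $D_0^0-D_n^0+\sum_{j=1}^nD_j^1$, and $\max_n|D_n^0|\prec\e^{0.3}$.
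\end{proof}

Let $(Q^\e,P^\e)(\tau)=\xi_{\lfloor\tau/(\e^2\Delta)\rfloor}$. On $[0,\tau_0]$, the pair $(Q^\e,P^\e/M)$ is uniformly within $O_\prec(\e^{0.3})$ of the process in Theorem \ref{thm:main}(ii).

Corollary \ref{cor:mart} with $\varphi=P^2$, together with optional stopping, shows that $\sup_{\tau\le\tau_0}|P^\e|$ is tight. Next apply the corollary to $\arctan P$ and to its square, and use $(a'-a)^2=a'^2-a^2-2a(a'-a)$. For bounded stopping times $\sigma\le\sigma'\le\sigma+\eta$, this gives
\[
\E\big(\arctan P^\e(\sigma')-\arctan P^\e(\sigma)\big)^2\lesssim\eta+o(1).
\]
By Aldous' criterion \cite{Al78}, $P^\e$ is tight in the Skorokhod space. Its jumps tend to zero, so all limits are continuous. Since $Q$ is the integral of $V$ in the time $\tau$, the pair $(Q^\e,P^\e)$ is tight as well.

By Corollary \ref{cor:mart} for $\varphi\in C_c^\infty(\R^2)$ and Lemma \ref{lem:gamma}, every limit solves the martingale problem for
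\[
\frac PM\,\partial_Q+\gamma\Big(\partial_P^2-\frac PM\,\partial_P\Big),
\]
with $Q(0)=0$ and $P(0)\sim N(0,M)$. This is the martingale problem of the linear equation \eqref{eq:langevin}, with $P=MV$, and it has a unique solution. Theorem \ref{thm:main} follows. \qed

\section{Application to domain wall diffusion}\label{sec:appl}

We return to the original units and write $\vartheta=\e^2$ for the temperature. Theorem \ref{thm:main} says that the wall feels the friction force $-\gamma\vartheta\dot X$. Since $V_t$ has bounded moments, it also gives the velocity autocorrelation,
\[
\lim_{\vartheta\downarrow0}\ \vartheta^{-1}\,\E\big[\dot X_0\,\dot X_{\tau/\vartheta}\big]=\frac1M\,e^{-\gamma\tau/M}.
\]

Einstein's relation predicts the diffusion constant $\vartheta/(\gamma\vartheta)=1/\gamma$, which does not depend on the temperature. Diffusion is only visible after many relaxation times, so this prediction lies outside the range of Theorem \ref{thm:main}. However, the error in Corollary \ref{cor:mart} is a power of $\e$, which allows us to reach such times.

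\begin{thm}\label{thm:diff}
Assume (A1)-(A3), and let $\phi$ solve \eqref{eq:wave} with initial law $\mu_\e$. There is $\beta_0>0$ such that the following holds for every $\beta\in(0,\beta_0)$ and $\tau_0>0$. With $t_\e=\e^{-2-\beta}$, the process
\[
t_\e^{-1/2}\big(X_{\tau t_\e}-X_0\big)
\]
converges in law in $C([0,\tau_0],\R)$ to $\sqrt{2/\gamma}\,B$, as $\e\downarrow0$.
\end{thm}

\begin{proof}
Take $\beta_0=\delta/2$, and let $Z=\e^{\beta/2}(Q+P/\gamma_\e)$. This is well defined for small $\e$, since $\gamma_\e\to\gamma>0$. As $\sup_{t\le T}|P_t|\prec1$, the process in the statement differs from $Z_{\tau t_\e}$ by $O_\prec(\e^{\beta/2})$, uniformly in $\tau$. The same holds if $Z$ is evaluated at the points $\xi_j$.

For $f\in C_b^3(\R)$, the function $f(Z)$ is a test function. The first order terms in $\mathcal A_\e$ cancel, so that
\[
\mathcal A_\e f(Z)=\e^\beta\gamma_\e^{-1}f''(Z).
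\]
Apply Corollary \ref{cor:mart} with $\tau$ of order $\e^{-\beta}$. Up to a uniform error which tends to zero in $L^1$, the process
\[
f(Z_{\tau t_\e})-\gamma_\e^{-1}\int_0^\tau f''(Z_{\sigma t_\e})\,d\sigma
\]
is then a martingale. The choice $f(x)=1-e^{-x^2/a^2}$ with $a$ large, together with optional stopping, shows that $\sup_{\tau\le\tau_0}|Z_{\tau t_\e}|$ is tight. The choices $f=\arctan$ and $f=\arctan^2$ verify Aldous' criterion as before. Every limit is continuous, starts at zero, and solves the martingale problem for $\gamma^{-1}\partial_x^2$. It is therefore $\sqrt{2/\gamma}\,B$.
\end{proof}

\end{document}
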